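\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\codim}{codim}
\newcommand{\mm}{\mathfrak m}
\newcommand{\TT}{\mathcal T}
\newcommand{\sat}{\mathrm{sat}}

\begin{document}

\title[The Eisenbud--Goto conjecture for subspace arrangements]{Localizations at linear forms and the Eisenbud--Goto conjecture for subspace arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Eisenbud--Goto conjecture for unions of linear subspaces: if $d$ subspaces of codimension $c$ span projective space and their union is connected in codimension one, then its ideal has regularity at most $d-c+1$. This is a special case of a bound for arbitrary subspace arrangements, which also contains the theorem of Derksen and Sidman. The proof follows an ideal through its localizations at linear forms. The same method shows that regularity is subadditive on products of any number of monomial complete intersections.
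\end{abstract}

\maketitle

\section*{Introduction}

Let $X\subset \mathbb P^N$ be a reduced equidimensional scheme over an algebraically closed field which lies in no hyperplane and is connected in codimension one. The Eisenbud--Goto conjecture \cite{EG}, in the form given in \cite[Chapter 5]{E2}, predicts that the Castelnuovo--Mumford regularity of its ideal satisfies
\[
\reg I_X\leq \deg X-\codim X+1.
\]
The inequality holds if $X$ is arithmetically Cohen--Macaulay \cite{EG}, and it holds for curves, by \cite{GLP} in the irreducible case and by \cite{Gi} in the connected case. McCullough and Peeva \cite{MP} showed that it fails in general, even for irreducible $X$. The problem is therefore to decide for which natural classes of schemes it is true.

The most basic reducible schemes are the unions of linear subspaces. Here the degree is the number $d$ of components. Derksen and Sidman \cite{DS1} proved that $\reg I_X\leq d$ for every such union. For arrangements of codimension $c$ which are connected in codimension one, the conjecture asks for the bound $d-c+1$. This is known for coordinate subspaces by a theorem of Terai \cite{T}, which was extended to all squarefree monomial ideals in \cite{JKKK}. It is also known for lines \cite{Gi} and for $d=c+1$, see \cite{EG} and \cite{EGHP}. As far as we know, the general case has remained open. The main purpose of this paper is to settle it. In Corollary~\ref{EGconj} we prove the conjecture for all subspace arrangements, over any field. The bound is attained for all possible values of the dimension, the codimension and the degree (Example~\ref{examples}). It is derived from Theorem~\ref{main}, which needs no hypothesis on dimensions or connectedness and contains the bound of Derksen and Sidman as another special case.

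Our method is related to the idea of Bandari and Herzog \cite{BH} to study a monomial ideal $I$ through the whole family of its colon ideals $I:u$. For squarefree $I$ these are its monomial localizations. They show that the polymatroidal ideals are precisely those for which all members of this family have a linear resolution, and in \cite[Proposition 2.11]{BH} they recover an ideal from its localizations by a saturation argument. The class of polymatroidal ideals is thus stable under localization, and the degree drops by one with each variable of the support that is divided out. We construct a class of subspace arrangements which behaves in a similar way when variables are replaced by linear forms. The passage from the localizations back to the ideal is then provided by the approximation theorem of Derksen and Sidman \cite{DS2}, which we recall with a proof in Section~\ref{localsection}.

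The difficulty is that the arrangements in the conjecture do not form such a class. Localizing at a linear form deletes components. This can destroy the connectedness, and it can raise the regularity by an arbitrary amount. In Section~\ref{treesection} we get around this by placing the subspaces on the vertices of a tree, and by keeping deleted subspaces in the tree as auxiliary vertices. Spanning trees weighted by the dimensions of intersections already occur in the study of $2$-regular arrangements in \cite{EGHP}. The new ingredients are an invariant which charges for the branching at auxiliary vertices, and a way of finding enough localizations which lower this invariant.

In Section~\ref{productsection} we apply the same method to a question of Conca and Herzog \cite{CH}, who asked whether regularity is subadditive on products of complete intersections. Chardin, Minh and Trung \cite{CMT} showed that the answer is negative in general and positive for two monomial complete intersections. Their result leaves open the case of more monomial factors. We prove the inequality for any number of complete intersections generated by products of linear forms (Theorem~\ref{products}).

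\section{Localizations at linear forms and regularity}
\label{localsection}

Let $K$ be a field, $S=K[x_1,\ldots,x_n]$ the standard graded polynomial ring and $\mm=(x_1,\ldots,x_n)$. All ideals are graded. Extending the field commutes with finite intersections and products of ideals and does not change regularity, so we assume throughout that $K$ is infinite. The zero module has regularity $-\infty$, and $\reg I=\reg S/I+1$ for $0\neq I\neq S$. We write $I^{\sat}=I:\mm^\infty$.

If $I$ is an intersection of ideals generated by linear forms and $\ell$ is a linear form, then $I:\ell=I:\ell^\infty$ is the intersection of those components which do not contain $\ell$. For a squarefree monomial ideal and a variable $\ell$, this is a monomial localization in the sense of \cite{BH}. It will be useful to be allowed to delete only some of the components containing $\ell$.

\begin{Definition}
Let $I$ be an ideal and $\ell$ a linear form. An ideal $J$ is a \emph{partial localization} of $I$ at $\ell$ if $I\subset J\subset I:\ell$.
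\end{Definition}

We need the following standard fact, see \cite[Proposition 20.20]{E1}.

\begin{Lemma}
\label{section}
Let $y$ be a nonzero linear form which is a nonzerodivisor on $S/I^{\sat}$. Then
\[
\reg S/I=\max\bigl\{\reg S/(I,y),\ \sup\{k: (I^{\sat}/I)_k\neq 0\}\bigr\}.
\]
\end{Lemma}

Let $W\subset S_1$ be a space of linear forms. We say that an ideal is \emph{defined over} $W$ if it is generated by elements of the subring $K[W]$. Since $S$ is a polynomial ring over $K[W]$, finite intersections and products of such ideals are again defined over $W$, and their regularity may be computed in $K[W]$. The next result is a form of the approximation theorem of Derksen and Sidman \cite{DS2}.

\begin{Proposition}
\label{approx}
Let $r\geq 0$ be an integer, let $\ell_1,\ldots,\ell_s$ be linear forms spanning $W$, and let $I,J_1,\ldots,J_s$ be ideals defined over $W$. Suppose that, for each $i$, the ideal $J_i$ is a partial localization of $I$ at $\ell_i$ and $\reg S/J_i\leq r-1$. Then $\reg S/I\leq r$.
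\end{Proposition}

\begin{proof}
Replacing $S$ by $K[W]$ we may assume that $W=S_1$. We use induction on $n$. If $n=0$, then $\reg S/I\leq 0\leq r$.

Let $n>0$. Since $K$ is infinite, there is a nonzero linear form $y$ which is a nonzerodivisor on $S/I^{\sat}$ and on all $S/J_i^{\sat}$. By Lemma~\ref{section} we have $\reg S/(J_i,y)\leq r-1$. Hence the images of $I$, the $J_i$ and the $\ell_i$ in $S/(y)$ satisfy our hypotheses, and $\reg S/(I,y)\leq r$ by induction. In view of Lemma~\ref{section} it remains to show that every homogeneous $f\in I^{\sat}$ of degree greater than $r$ belongs to $I$.

The class of $f$ in $S/(I,y)$ is annihilated by a power of $\mm$ and its degree exceeds the regularity, so it is zero. Thus $f-yg\in I$ for a homogeneous $g$ of degree at least $r$. Then $yg\in I^{\sat}$, and therefore $g\in I^{\sat}\subset J_i^{\sat}$ for all $i$. Since $\deg g>\reg S/J_i$, we get $g\in J_i$, and so $\ell_ig\in I$. The $\ell_i$ span $S_1$. It follows that $yg\in I$, and hence $f\in I$.
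\end{proof}

Polymatroidal ideals illustrate the use of this proposition. Recall that a monomial ideal $I$ generated in one degree is \emph{polymatroidal} if, whenever $u,v$ are minimal monomial generators with $\deg_{x_i}u>\deg_{x_i}v$, there is $j$ with $\deg_{x_j}u<\deg_{x_j}v$ and $x_ju/x_i\in I$. By \cite[Theorem 1.1]{BH}, all colon ideals $I:u$ of such an ideal by monomials are polymatroidal and have a linear resolution. If $I$ is generated in degree $d$ and $x_i$ divides a minimal generator, then the least degree of an element of $I:x_i$ is $d-1$. So $I:x_i$ is polymatroidal of degree $d-1$, or equal to $S$ if $d=1$. Thus the class is stable under localization, and it carries an invariant which drops at a spanning set of linear forms. We now construct a class of subspace arrangements with these two properties.

\section{The regularity of subspace arrangements}
\label{treesection}

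Let $E=K^n$, so that $S_1$ is the dual space of $E$. In this section all dimensions are dimensions of vector spaces. For a subspace $A\subset E$ we denote by $P_A$ the ideal generated by the linear forms vanishing on $A$. Note that $\reg S/P_A=0$ and $P_A+P_B=P_{A\cap B}$.

\begin{Definition}
A \emph{tree of subspaces} $\TT$ consists of a finite tree $T$, a subspace $A_v\subset E$ for each vertex $v$ of $T$, and a nonempty set $M$ of vertices. The vertices in $M$ are called \emph{marked}. The subspaces need not be distinct. We set
\begin{align*}
I(\TT)&=\bigcap_{v\in M}P_{A_v},\\
e(\TT)&=\sum_{v}\dim A_v-\sum_{vw\text{ an edge}}\dim (A_v\cap A_w)-\dim\sum_v A_v,\\
p(\TT)&=\sum_{v\notin M}\max\{\deg v-2,\,0\},
\end{align*}
and $b(\TT)=e(\TT)+p(\TT)$. Here $\deg v$ is the number of neighbors of $v$.
\end{Definition}

Only the marked vertices contribute to the ideal, while $e(\TT)$ involves all vertices and does not depend on $M$. We first record how $e(\TT)$ changes under three operations on the tree.

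\begin{Lemma}
\label{operations}
Let $\TT$ be a tree of subspaces and $v$ a vertex, and put $B=\sum_{u\neq v}A_u$.
\begin{enumerate}
\item[(a)] If $v$ is a leaf with neighbor $w$, then deleting $v$ lowers $e(\TT)$ by
\[
\dim(A_v\cap B)-\dim(A_v\cap A_w)\geq 0.
\]
In particular, $e(\TT)\geq 0$ for every $\TT$.
\item[(b)] If $v$ has exactly two neighbors $w$ and $w'$, then deleting $v$ and joining $w$ to $w'$ does not increase $e(\TT)$.
\item[(c)] If $R$ is a subtree, then contracting $R$ to one vertex with subspace $A_R=\sum_{u\in R}A_u$ does not increase $e(\TT)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Deleting $v$ lowers the dimension of the sum of all subspaces by $\dim A_v-\dim(A_v\cap B)$. This gives the formula in (a). The last assertion of (a) follows by induction, because $e=0$ for a tree with one vertex.

In the situation of (b), put $F=A_v\cap A_w$ and $G=A_v\cap A_{w'}$. The old value of $e$ minus the new one is
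\[
\dim(A_v\cap B)-\dim F-\dim G+\dim(A_w\cap A_{w'}).
\]
This is nonnegative, since $F+G\subset A_v\cap B$ and $F\cap G\subset A_w\cap A_{w'}$.

For (c) it suffices to contract one edge $uw$. The terms $\dim A_u+\dim A_w-\dim(A_u\cap A_w)$ are replaced by the equal term $\dim(A_u+A_w)$. The intersections along the other edges can only grow, and the sum of all subspaces is unchanged.
\end{proof}

We come to the main result.

\begin{Theorem}
\label{main}
For every tree of subspaces $\TT$ one has
\[
\reg S/I(\TT)\leq e(\TT)+p(\TT)+1.
\]
\end{Theorem}

\begin{proof}
Write $I=I(\TT)$ and $b=b(\TT)$. We use induction on the sum of $b$ and the number of vertices. If there is only one vertex, then $\reg S/I=0$. So assume that $T$ has at least two vertices, and hence at least two leaves.

\medskip
\emph{Step 1: reductions.} If an unmarked vertex has degree $1$ or $2$, we remove it as in Lemma~\ref{operations}(a) or (b). This leaves $I$ unchanged and increases neither $e$ nor $p$, so the assertion follows by induction. We may therefore assume that all unmarked vertices have degree at least $3$. In particular, all leaves are marked.

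Let $v$ be a leaf with neighbor $w$, and put $B=\sum_{u\neq v}A_u$. Deleting $v$ gives a tree of subspaces $\TT-v$ with $b(\TT-v)\leq b$. Its ideal $J$ satisfies $I=J\cap P_{A_v}$. Suppose that $w$ is marked and $A_v\cap B=A_v\cap A_w$. Then $P_B\subset J\subset P_{A_w}$, and adding $P_{A_v}$ to these three ideals shows that $J+P_{A_v}=P_{A_v\cap A_w}$. The exact sequence
\[
0\longrightarrow S/I\longrightarrow S/J\oplus S/P_{A_v}\longrightarrow S/P_{A_v\cap A_w}\longrightarrow 0
\]
yields $\reg S/I\leq\max\{\reg S/J,1\}$, which is at most $b+1$ by induction.

Hence we may assume that no leaf is of this kind. If $w$ is marked, then deleting $v$ lowers $e$ by Lemma~\ref{operations}(a). If $w$ is unmarked, then $\deg w\geq 3$ and deleting $v$ lowers $p$. Thus
\begin{equation}
\label{leaf}
b(\TT-v)\leq b-1\quad\text{for every leaf } v.
\end{equation}

\medskip
\emph{Step 2: construction of partial localizations.} Let $Z=\bigcap_{v\in M}A_v$, and let $W$ be the space of linear forms vanishing on $Z$. We claim that for each $z\in E\setminus Z$ there exist a form $\ell\in W$ and a tree of subspaces $\TT'$ such that
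\begin{enumerate}
\item[(i)] $\ell(z)\neq 0$;
\item[(ii)] $I(\TT')$ is defined over $W$ and is a partial localization of $I$ at $\ell$;
\item[(iii)] $b(\TT')\leq b-1$, and $\TT'$ has no more vertices than $\TT$.
\end{enumerate}

Suppose first that $z\notin A_v$ for some leaf $v$. Choose $\ell$ vanishing on $A_v$ with $\ell(z)\neq0$, and let $\TT'=\TT-v$. Then $\ell\in W$ since $v$ is marked, (i) and (ii) are clear, and (iii) follows from (\ref{leaf}).

Now suppose that $z\in A_v$ for all leaves $v$. Since $z\notin Z$, there is a marked vertex $v_0$ with $z\notin A_{v_0}$. Among the subtrees $R$ which contain $v_0$ and satisfy $z\notin A_R$, choose one which is maximal under inclusion. Let $w_1,\ldots,w_t$ be the vertices outside $R$ which have a neighbor in $R$. As $T$ is a tree, each $w_i$ has exactly one such neighbor. No leaf of $T$ lies in $R$, and so
\[
t=2+\sum_{u\in R}(\deg u-2)\geq 2.
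\]
Let $\TT'$ be obtained by contracting $R$ to a single \emph{unmarked} vertex with subspace $A_R+Kz$. The other vertices keep their subspaces and their marks. The leaves of $T$ survive, so $\TT'$ has marked vertices. The new vertex has degree $t$ and all other degrees are unchanged. Hence
\begin{equation}
\label{pchange}
p(\TT')\leq p(\TT)+t-2.
\end{equation}

To estimate $e(\TT')$, we first give the new vertex the subspace $A_R$. By Lemma~\ref{operations}(c) this does not increase $e$. Then we enlarge $A_R$ to $A_R+Kz$. This raises the dimension at the new vertex by one. It does not change the sum of all subspaces, because $z$ lies in the subspace of a leaf. By the maximality of $R$ we have $z\in A_R+A_{w_i}$ for every $i$, and therefore
\begin{align*}
\dim\bigl((A_R+Kz)\cap A_{w_i}\bigr)&=\dim A_R+1+\dim A_{w_i}-\dim(A_R+A_{w_i})\\
&=\dim(A_R\cap A_{w_i})+1.
\end{align*}
So the intersection grows by one along each of the $t$ edges at the new vertex, and
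\begin{equation}
\label{echange}
e(\TT')\leq e(\TT)+1-t.
\end{equation}
Adding (\ref{pchange}) and (\ref{echange}) we obtain (iii).

Finally choose $\ell$ vanishing on $A_R$ with $\ell(z)\neq 0$. Since $Z\subset A_{v_0}\subset A_R$, we have $\ell\in W$. The ideal $I(\TT')$ is the intersection of the $P_{A_v}$ with $v\in M\setminus R$, so it is defined over $W$ and contains $I$. Moreover $\ell\in P_{A_v}$ for all $v\in R$, whence $\ell\, I(\TT')\subset I$. This proves the claim.

\medskip
\emph{Step 3: conclusion.} The forms $\ell$ constructed in Step~2 lie in $W$ and have no common zero outside $Z$. Therefore finitely many of them span $W$. By (iii) and the induction hypothesis, the corresponding ideals satisfy $\reg S/I(\TT')\leq b$. Since $I$ is defined over $W$, Proposition~\ref{approx} with $r=b+1$ gives $\reg S/I\leq b+1$.
\end{proof}

Distinct subspaces $A_1,\ldots,A_d$ of the same dimension $m$ are \emph{connected in codimension one} if the graph on $\{1,\ldots,d\}$, whose edges are the pairs $ij$ with $\dim(A_i\cap A_j)=m-1$, is connected. The union of the corresponding projective subspaces has degree $d$ and ideal $\bigcap_iP_{A_i}$. It lies in no hyperplane if and only if the $A_i$ span $E$, and its codimension is $n-m$. Thus the next result is the Eisenbud--Goto conjecture for subspace arrangements.

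\begin{Corollary}
\label{EGconj}
Let $A_1,\ldots,A_d$ be distinct subspaces of codimension $c\geq 1$ which span $E$ and are connected in codimension one. Then
\[
\reg (P_{A_1}\cap\cdots\cap P_{A_d})\leq d-c+1.
\]
\end{Corollary}

\begin{proof}
Put $m=n-c$. Choose a spanning tree of the above graph and mark all its vertices. The resulting tree of subspaces has $p=0$ and
\[
e=dm-(d-1)(m-1)-(m+c)=d-c-1.
\]
Theorem~\ref{main} gives $\reg S/I\leq d-c$ for the intersection $I$.
\end{proof}

For arbitrary arrangements we obtain the following bounds. The second one is the theorem of Derksen and Sidman \cite{DS1}.

\begin{Corollary}
\label{general}
Let $A_1,\ldots,A_d$ be proper subspaces of $E$ with $d\geq 2$, and let $I=\bigcap_{i=1}^dP_{A_i}$.
\begin{enumerate}
\item[(a)] For every tree $T$ on $\{1,\ldots,d\}$,
\[
\reg I\leq 2+\sum_{i=1}^d\dim A_i-\sum_{ij\text{ an edge of }T}\dim(A_i\cap A_j)-\dim\sum_{i=1}^dA_i.
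\]
\item[(b)] $\reg I\leq d$.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (a), mark all vertices of $T$. For (b), take a star whose marked leaves carry the $A_i$ and whose unmarked center carries $E$. Then $e=0$ and $p=d-2$.
\end{proof}

The first of the following examples shows that Corollary~\ref{EGconj} is sharp. The other two show why the proof of Theorem~\ref{main} needs unmarked vertices and why it does not suffice to delete leaves.

\begin{Example}
\label{examples}
(a) Let $m,c\geq 1$ and $d\geq c+1$, and put $q=d-c+1$. Let $E=E_0\oplus\langle g_1,\ldots,g_{c-1}\rangle$ with $\dim E_0=m+1$. Choose distinct hyperplanes $A_1,\ldots,A_q$ of $E_0$ and a hyperplane $F$ of $A_1$. The $A_i$ together with the spaces $F+Kg_j$ are $d$ subspaces of dimension $m$ and codimension $c$ which span $E$ and are connected in codimension one. Some minimal generator of their ideal $I$ does not vanish on $E_0$. Its restriction to $E_0$ vanishes on $q$ distinct hyperplanes, so its degree is at least $q$. Hence $\reg I=d-c+1$.

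(b) Let $q\geq 3$, and let $E$ have basis $f_1,\ldots,f_q,g_1,\ldots,g_q$ with coordinates $x_1,\ldots,x_q,y_1,\ldots,y_q$. Put $A_0=\langle f_1,\ldots,f_q\rangle$, and for $i\geq 1$ let $A_i$ be spanned by $g_i$ and the $f_j$ with $j\neq i$. The star with center $A_0$ has $e=0$, so the ideal $I$ of $A_0\cup\cdots\cup A_q$ has regularity $2$. The localization $I:(y_1+\cdots+y_q)$ is the ideal of $A_1\cup\cdots\cup A_q$, and $x_1\cdots x_q$ is one of its minimal generators. It is the ideal of the same star with the center unmarked, for which $p=q-2$. So its regularity is exactly $q$, and the term $p(\TT)$ in Theorem~\ref{main} cannot be omitted.

(c) Let $E=K^6$, and consider the path of coordinate subspaces with index sets $123$, $234$, $345$, $456$, $156$, all marked. Here $e=1$. Both leaves contain the first basis vector $z$, so the linear forms vanishing on a leaf do not span $S_1$. Step~2 takes for $R$ the three middle vertices and for $\ell$ the variable $x_1$. It replaces $R$ by an unmarked vertex carrying $E$, and the new tree has $b=0$.
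\end{Example}

Order the vertices of the tree in Corollary~\ref{general}(a) so that each $i\geq 2$ has a neighbor $\pi(i)<i$. By Lemma~\ref{operations}(a), the bound stated there equals $2+\delta_2+\cdots+\delta_d$, where
\[
\delta_i=\dim\bigl(A_i\cap(A_1+\cdots+A_{i-1})\bigr)-\dim(A_i\cap A_{\pi(i)}).
\]
In the situation of Corollary~\ref{EGconj} each $\delta_i$ is $0$ or $1$. In general the $\delta_i$ may be large, and we do not know the answer to the following question.

\begin{Question}
Is it always true that $\reg I\leq 2+|\{i:\delta_i\neq 0\}|$?
\end{Question}

\section{Products of complete intersections}
\label{productsection}

In this section we describe a second class of ideals to which Proposition~\ref{approx} applies. We call an ideal a \emph{split complete intersection} if it is generated by a regular sequence $f_1,\ldots,f_h$, with $h\geq 1$, in which each $f_i$ is a product of linear forms. By the Koszul complex its regularity is $1+\sum_i(\deg f_i-1)$. Monomial complete intersections and nonzero ideals generated by linear forms are split.

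Conca and Herzog \cite{CH} proved that products of ideals generated by linear forms, and products of polymatroidal ideals, have linear resolutions. The first of these results was derived by approximation in \cite{DS2}. The next theorem extends both of them, as well as the theorem of \cite{CMT} on the product of two monomial complete intersections.

\begin{Theorem}
\label{products}
Let $I_1,\ldots,I_s$ be nonzero proper ideals of $S$, each of which is a split complete intersection or a polymatroidal ideal. Then
\[
\reg (I_1\cdots I_s)\leq \reg I_1+\cdots+\reg I_s.
\]
\end{Theorem}

\begin{proof}
Put $I=I_1\cdots I_s$ and $\rho=\sum_j\reg I_j\geq 1$. We show by induction on $\rho$ that $\reg S/I\leq\rho-1$. To each $I_j$ we attach a finite set $\Phi_j$ of linear forms, and to each $\ell\in\Phi_j$ a partial localization $I_j'$ of $I_j$ at $\ell$.

If $I_j$ is polymatroidal, let $\Phi_j$ be the set of variables which divide a minimal monomial generator, and put $I_j'=I_j:\ell$. As explained at the end of Section~\ref{localsection}, it follows from \cite[Theorem 1.1]{BH} that $I_j'$ is either $S$ or a polymatroidal ideal of regularity $\reg I_j-1$.

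Otherwise $I_j=(f_1,\ldots,f_h)$ is a split complete intersection. Fix factorizations of the $f_i$ into linear forms and let $\Phi_j$ be the set of all factors. For $\ell\in \Phi_j$ choose an $f_i$ of which $\ell$ is a factor, and let $I_j'$ be obtained by replacing $f_i$ with $f_i/\ell$. If $\deg f_i=1$, then $I_j'=S$. If $\deg f_i>1$, then $I_j'$ is a proper ideal with $h$ generators which contains an ideal of height $h$. So it is a split complete intersection, and its regularity is $\reg I_j-1$.

For $\ell\in\Phi_j$ let $J$ be the product obtained from $I$ by replacing $I_j$ with $I_j'$. Then $\ell J\subset I\subset J$. Either $J=S$, or $J$ is a product of ideals of the two given types whose regularities add up to at most $\rho-1$. By induction, $\reg S/J\leq\rho-2$ in both cases. All these ideals are defined over the span $W$ of $\Phi_1\cup\cdots\cup\Phi_s$. Hence Proposition~\ref{approx} with $r=\rho-1$ completes the proof.
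\end{proof}

\begin{Corollary}
If $I_1,\ldots,I_s$ are monomial complete intersections, then $\reg (I_1\cdots I_s)\leq \reg I_1+\cdots+\reg I_s$.
\end{Corollary}

Equality holds when the ideals involve pairwise disjoint sets of variables, since the minimal resolution of the product is then the tensor product of the minimal resolutions of the factors. By the examples in \cite{CMT}, the inequality does not extend to arbitrary complete intersections.

\end{document}
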